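\documentclass[11pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\P{\mathbb P}\def\E{\mathbb E}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\LL{\mathbb L}\def\eps{\varepsilon}\def\cc{\mathbf c}\def\La{\Lambda}
\newcommand{\indic}[1]{\mathbf 1_{\{#1\}}}

\begin{document}
\title{Gaussian multiplicative chaos and the maximum\\ of the six-vertex height function}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that exponentials of the height function of the six-vertex model with weights $\mathbf a=\mathbf b=1$ and $1\le\cc\le2$, taken with no smoothing, converge to Gaussian multiplicative chaos for every subcritical parameter. We also find the leading order of the maximum and the exponent for the number of thick points. For a uniform graph homomorphism from a box of side $N$ in $\Z^2$ to $\Z$, the maximum is $(2\sqrt3/\pi+o(1))\log N$. The proof starts from the recent central limit theorem for the model and needs no rate of convergence in it.
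\end{abstract}

\section{Introduction}

The six-vertex model describes a random function $h:\Z^2\to\Z$ which changes by $\pm1$ along every edge, with a weight $\cc$ for each unit square on which it takes only two values. When $\cc=1$ this is square ice, or the uniform graph homomorphism to $\Z$. The study of the range of random homomorphisms goes back to \cite{BHM,BYY}. For $\cc\le2$ the surface is rough and resembles a Gaussian free field (GFF). One therefore expects that the measures
\begin{equation}\label{goal}
\sum_{u\in\Z^2}e^{\gamma h(u)}\delta_{u/N},
\end{equation}
suitably normalised, converge to the Gaussian multiplicative chaos (or Liouville measure) of that field, and that $h$ has the same extreme values to first order.

Logarithmic bounds on the variance were proved in \cite{DHLRR} for square ice, and by Duminil-Copin, Karrila, Manolescu and Oulamara \cite{DKMO} for $1\le\cc\le2$; see also \cite{GP,GL}. Very recently Duminil-Copin, Kozlowski, Lammers and Manolescu \cite{DKLM} proved convergence to the GFF in the plane for $\sqrt3\le\cc\le2$. The preprint \cite{OAI} extends this to $0<\cc\le2$, and convergence in domains is the subject of \cite{ADHLM}. These limit theorems concern typical fluctuations. The measure \eqref{goal} is carried by sites where an event of polynomially small probability occurs, so they do not determine its limit. Crossing estimates do reach such events, but lose a constant in the exponent.

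For the discrete GFF, the maximum and the thick points are understood through the work of Bolthausen, Deuschel and Giacomin \cite{BDG}, Daviaud \cite{Dav}, and Biskup and Louidor \cite{BL}. Belius and Wu \cite{BW} found the leading order of the maximum for real-valued fields with a uniformly convex potential, and Schweiger, Wu and Zeitouni \cite{SWZ} proved tightness. These two papers rely on the Brascamp--Lieb inequality and on couplings with polynomially small errors, tools which do not apply to the six-vertex model.

In this paper we prove that \eqref{goal} converges in the whole subcritical phase, and we find the leading order of the maximum. To our knowledge both questions were open for the interacting model. Our starting point is Berestycki's construction of Gaussian multiplicative chaos \cite{B}: after discarding the points which are too thick at some scale, a second moment computation works up to the critical parameter.

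\medskip\noindent\textbf{Setting:} Fix $\cc\in[1,2]$. Call a vertex of $\Z^2$ \emph{black} if the sum of its coordinates is even, and \emph{white} otherwise. Each unit square has a black diagonal $e$ and a white diagonal $e^*$. The black diagonals are the edges of a rotated square lattice $\LL$, whose faces we identify with the white vertices. A \emph{domain} $D$ is the closed region bounded by a simple cycle $\partial D$ of $\LL$. A \emph{height function} on $D$ is a map $h:D\cap\Z^2\to\Z$ which vanishes on $\partial D$ and changes by $\pm1$ between neighbours. A unit square is \emph{flat} if $h$ is constant on each of its diagonals. The law $\P_D$ gives $h$ a weight $\cc$ for each flat square with all four vertices in $D$.

We write $|\cdot|$ for the supremum norm, $\La_s(w)=\{y\in\R^2:|y-w|\le s\}$ and $\La_s=\La_s(0)$. We extend $h$ to the plane by its value at the nearest lattice point, and set
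$$g=\frac1{2\pi\arcsin(\cc/2)},\qquad \xi=\xi(\gamma)=\frac{g\gamma^2}2 .$$
We take two results about the model from the literature.
\begin{itemize}
\item[(A)] \emph{Circuit estimate} \cite{DKMO}. For all $k,\ell>0$ there is $p>0$ such that the following holds for large $n$. In any box containing $\La_{2n}$, with any admissible boundary values in $[-\ell,\ell]$, there is with probability at least $p$ a lattice loop in $\La_{2n}$ surrounding $\La_n$ on which $h\ge k$.
\item[(B)] \emph{Central limit theorem.} Let $\P$ be the translation-invariant state of slope zero. It is the local limit of the gradient of $h$ under $\P_D$ as $D\uparrow\R^2$, and also of the model on balanced tori (see \cite{GL,DKLM}). If $f\in C_c^\infty(\R^2)$ has integral zero, then under $\P$ the variable $\int h(Ny)f(y)\,dy$ converges in law, as $N\to\infty$, to a centred Gaussian of variance $-g\iint\log\|y-y'\|_2\,f(y)f(y')\,dy\,dy'$.
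\end{itemize}
The convergence in (B) is due to \cite{DKLM} for $\cc\ge\sqrt3$. For $\cc<\sqrt3$ we quote it from \cite{OAI}, so in that range our theorems depend on that preprint.

Fix a smooth probability density $\theta$ supported in $\La_{1/2}$, and for $r\ge8$ put $h_r(w)=\int h(w+ry)\theta(y)\,dy$. Let $\Phi$ be the limiting field in (B), with the additive constant fixed by $(\Phi,\theta)=0$, and define $\Phi_\eps$ in the same way as $h_r$. Its covariance is $-g\log\|y-y'\|_2$ plus a continuous function. By \cite[Theorem 1.1]{B}, for $0<\gamma<2/\sqrt g$ the limit
$$\mu(dy)=\lim_{\eps\to0}\eps^{\xi}e^{\gamma\Phi_\eps(y)}dy$$
exists in probability and is nontrivial.

\begin{thm}\label{T:conv}
Let $0<\gamma<2/\sqrt g$. There is a deterministic function $m>0$, with $m(\lambda N)/m(N)\to\lambda^{\xi}$ for all $\lambda>0$, such that under $\P$
$$\mu_N=\frac1{N^2m(N)}\sum_{u\in\Z^2}e^{\gamma(h(u)-h_N(0))}\delta_{u/N}$$
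converges in law to $\mu$ for the vague topology. This holds jointly with the convergence of the finite-dimensional marginals of $h(N\cdot)-h_N(0)$ to those of $\Phi$.
\end{thm}

\begin{thm}\label{T:max}
Fix $K>1$ and consider domains with $\La_N\subset D\subset\La_{KN}$. As $N\to\infty$, in $\P_D$-probability,
$$\frac{\max_Dh}{\log N}\to2\sqrt g=\sqrt{\frac2{\pi\arcsin(\cc/2)}},\qquad
\frac{\log\#\{u:h(u)\ge b\log N\}}{\log N}\to2-\frac{b^2}{2g},$$
the second limit holding for each $0<b<2\sqrt g$.
\end{thm}

The function $m$ is defined in \eqref{m}. We do not show that it is asymptotic to a pure power.

\section{Main idea}

The argument of \cite{B} has three steps. Under the law biased by $e^{\gamma h(x)}$, the field near $x$ grows at a definite logarithmic rate, here $g\gamma$. Hence the points which exceed a slightly larger rate $\alpha$ at some scale can be removed at a small cost in $L^1$. What remains is bounded in $L^2$, and convergence reduces to a computation for two distant points. Each step rests on the Cameron--Martin formula. Applications to non-Gaussian fields, such as \cite{LOS,Jego}, replace it by exact formulae or precise asymptotics.

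We replace it by the geometry of level lines. In a known percolation representation, the circuits of constant height form a tree, and $h(x)$ is a sum of independent signs along the branch of $x$. (For continuum versions of this picture see \cite{MWW,APS}.) We define good points by a bound on the heights of these circuits. The two-point estimate is then short, because two branches are independent once they separate. Since the truncation leaves polynomial room, it suffices to know $\E e^{\gamma h(x)}$ up to small errors in the exponent, and a qualitative central limit theorem gives this.

To identify the limit, we show that the biased law forgets the details of the bias. Seen from far away, $e^{\gamma h(x)}$ and $e^{\gamma h_r(x)}$ are proportional. A suitable difference of the two therefore has almost zero conditional mean, and by the truncated second moment its sum over $x$ is negligible. For $r=\eps N$ the smoothed term is handled by (B). Comparing a microscopic with a mesoscopic count through a coupling is an idea of Garban, Pete and Schramm \cite{GPS}, who used it for critical percolation, where no truncation is needed.

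Below, $c,C,\delta$ are positive constants which may depend on $\cc,\gamma,\theta$ and change from line to line. They never depend on domains or scales. We write $\asymp$ for equality up to such constants.

\section{Nested circuits}

We often use the following planar fact. Take a finite set of faces of $\LL$, connected through edges, and add the finite components of its complement. The result is a domain whose boundary is part of the boundary of the original set. We call this \emph{filling}. For instance, it gives a domain between $\La_s(w)$ and $\La_{s+2}(w)$.

The next representation and its monotonicity come from \cite{GP,Lis,GL}. We prove the versions that we need. Put $\sigma(u)=(-1)^{h(u)/2}$ for black $u$ and $\tau(v)=(-1)^{(h(v)-1)/2}$ for white $v$, so that $h(v)-h(u)=\sigma(u)\tau(v)$ for neighbours. Height functions correspond bijectively to pairs $(\sigma,\tau)$ such that $\sigma=1$ on $\partial D$ and, in each square, $\sigma$ is constant on $e$ or $\tau$ is constant on $e^*$.

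Given $h$, declare an edge $e$ \emph{open} if $h$ is not constant on $e^*$, and closed if $h$ is not constant on $e$. In flat squares, open $e$ independently with probability $1/\cc$. Off the interior of $D$, set $\sigma=1$ and let all edges be open. If $\omega$ is the set of open edges, the weight of $(\sigma,\tau,\omega)$ is
\begin{equation}\label{weight}
\prod_{e\in\omega}\indic{\sigma\text{ constant on }e}\prod_{e\notin\omega}\indic{\tau\text{ constant on }e^*}(\cc-1)^{\indic{\sigma\text{ constant on }e}},
\end{equation}
with $0^0=1$. Write $\eta=(\sigma,\omega)$. Two properties can be read from \eqref{weight}.

\emph{Independent signs.} Given $\eta$, the spin $\tau$ takes independent uniform values on the clusters of $\{e^*:e\notin\omega\}$. In particular the conditional law of $h$ is symmetric.

\emph{Markov property.} Let $\Gamma\subset D$ be a domain. Given $\partial\Gamma\subset\omega$ and given $(h,\omega)$ off the interior of $\Gamma$, the pair $(h-h(\partial\Gamma),\omega)$ in $\Gamma$ has law $\P_\Gamma$.

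Let $\omega^\pm$ be the set of open edges whose endpoints have spin $\pm1$. A \emph{plus} (or \emph{minus}) \emph{domain} is a domain with boundary in $\omega^+$ (or $\omega^-$). By filling, among the plus domains which contain a given face and lie in a given box or domain, there is a largest one if there is any. It is determined by the configuration off its interior, so the Markov property applies to it. The same holds for minus domains.

Write $\eta\le\eta'$ if $\sigma\le\sigma'$, $\omega^+\subset\omega'^+$ and $\omega^-\supset\omega'^-$. We work in a large finite piece $(V,E)$ of $\LL$. A \emph{partial configuration} $\zeta$ prescribes the spins on some $V_0\subset V$ and the states of a set $E_0$ of edges with endpoints in $V_0$. Open edges always join equal spins. Let $\nu^\zeta$ be the law on extensions of $\zeta$ with weight
$$2^{k(\omega)+|\omega|}(\cc-1)^{\#\{e\notin\omega\cup E_0:\ \sigma\text{ constant on }e\}},$$
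where $k(\omega)$ is the number of clusters. Summing \eqref{weight} over $\tau$ and using Euler's formula shows that the law of $\eta$ under $\P_D$ is $\nu^\zeta$, with $\zeta$ plus and open off the interior of $D$. Conditioning on a larger partial configuration gives a law of the same form.

\begin{lemma}[Monotonicity]\label{L:mon}
If $\zeta\le\zeta'$ are defined on the same $(V_0,E_0)$, then $\nu^{\zeta'}$ stochastically dominates $\nu^\zeta$.
\end{lemma}

\begin{proof}
For $t\in[0,1]^E$ let $I(t)=2^{-|V|}\sum_{s\in\{\pm1\}^V}\prod_{uv\in E}(1+t_{uv}s_us_v)$. By Griffiths' inequalities, $\partial\log I/\partial t_e$ is nonnegative and increasing in the other coordinates. So $I$ is increasing and $I(t\vee t')I(t\wedge t')\ge I(t)I(t')$.

Set $t^\pm_e=\indic{e\in\omega^\pm}$ for $e\in E_0$, and $t_e^\pm=\cc^{-1}\indic{\sigma=\pm1\text{ at both ends of }e}$ otherwise. The factor $2^{k(\omega)}$ counts the $s$ which are constant on clusters. Summing over $\omega$ therefore gives $\sigma$ a weight proportional to
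$$W_\zeta(\sigma)=\cc^{\#\{e\notin E_0:\ \sigma\text{ constant on }e\}}\,I(t^+)\,I(t^-).$$
Let $\sigma,\sigma'$ extend the spins of $\zeta,\zeta'$. The vector $t^+$ of $(\sigma\vee\sigma',\zeta')$ is at least the maximum of those of $(\sigma,\zeta)$ and $(\sigma',\zeta')$, while that of $(\sigma\wedge\sigma',\zeta)$ is their minimum. The same holds for $t^-$ with the two roles exchanged. The exponent of $\cc\ge1$ is supermodular. Hence $W_{\zeta'}(\sigma\vee\sigma')W_\zeta(\sigma\wedge\sigma')\ge W_\zeta(\sigma)W_{\zeta'}(\sigma')$, and Holley's inequality orders the spins.

Given the spins, $\omega^+$ and $\omega^-$ are independent random-cluster models with cluster weight $2$ and edge parameters $2t_e^\pm/(1+t_e^\pm)$. These models are increasing in their edge parameters \cite{Grimmett}.
\end{proof}

\begin{lemma}[Coupling]\label{L:couple}
Let $x$ be a face of a domain $Q$, and let $\zeta\le\zeta'$ prescribe exactly the configuration off the interior of $Q$. We can couple $\eta\sim\nu^\zeta$ and $\eta'\sim\nu^{\zeta'}$ so that they agree on the largest plus domain of $\eta$ in $Q$ containing $x$, when it exists. We can also couple them so that they agree on the largest such minus domain of $\eta'$.
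\end{lemma}

\begin{proof}
Explore the faces which can be reached from outside $Q$ without crossing the set $\omega^+$ of $\eta$. Reveal the edges bordering these faces one at a time, each after its endpoints, in both configurations. By Lemma \ref{L:mon} we can keep the revealed parts ordered. If $x$ is not reached, its component $\Gamma$ among the unreached faces is the required domain. It is a plus domain for $\eta'$ too, and nothing in its interior has been revealed. The two conditional laws in $\Gamma$ are then equal, so we use the same sample for both. The second statement is symmetric.
\end{proof}

\begin{lemma}[Circuits]\label{L:circ}
There are $p,s_0>0$ such that the following holds for all $w\in\R^2$ and $s\ge s_0$.

(i) Under any $\P_D$, given $\eta$ outside $\La_{4s}(w)$, there is with probability at least $p$ a plus domain between $\La_s(w)$ and $\La_{4s}(w)$. If $\La_{4s}(w)\subset D$, the same is true for minus domains.

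(ii) There is a measure $\varpi$ of mass at least $p$, on domains containing $\La_s(w)$, such that $\P_D(\mathcal A)\ge\sum_\Gamma\varpi(\Gamma)\P_\Gamma(\mathcal A)$ for all $D\supset\La_{4s}(w)$ and all events $\mathcal A$ determined by $\eta$ in $\La_s(w)$.
\end{lemma}

\begin{proof}
We begin with an observation. Under any $\P_D$, take a connected component of the faces where $h\ge3$. Each edge of its boundary separates the values $3$ and $1$, so it is open and has height $2$. By filling,
\begin{equation}\label{level}
\text{each component of faces with $h\ge3$, or with $h\le-3$, lies in a minus domain.}
\end{equation}

Choose a domain $Q$ between $\La_{4s-4}(w)$ and $\La_{4s-2}(w)$. Under $\P_Q$, the heights on the boundary of a lattice box just inside $Q$ are bounded by an absolute constant. By (A), with probability at least $p$ there is a loop around $\La_s(w)$ on which $h\ge4$. The faces touching its black vertices form a connected set which covers the loop and has $h\ge3$. So with $\P_Q$-probability at least $p$, some minus domain contains $\La_s(w)$.

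Let $\nu^-$ be $\P_Q$ with $\sigma$ reversed. By Lemma \ref{L:mon}, the law $\P_D$ conditioned on $\eta$ off the interior of $Q$ dominates $\nu^-$. This remains true if $Q\not\subset D$, since prescribing further variables to be plus and open only increases the law. If $Q\subset D$, the conditioned law is also dominated by $\P_Q$. This proves (i).

For (ii), let $\varpi$ be the law under $\nu^-$ of the largest plus domain in $Q$ containing $\La_s(w)$, restricted to the event that it exists. Then apply Lemma \ref{L:couple}.
\end{proof}

Applying (i) at successive scales, from the outside in, we obtain for $1\le s\le t$
\begin{equation}\label{arm}
\P_D\big(\text{there is no plus domain between $\La_s(w)$ and $\La_t(w)$}\big)\le C(s/t)^\delta .
\end{equation}
This also bounds the probability that a path of $\omega^-$ crosses the annulus between the two boxes.

We now define the tree. The \emph{children} of $D$ are its maximal minus domains. By filling, distinct children share no face and no edge. The set of children is determined by the configuration off their interiors, because any other minus domain can be merged with the children that it overlaps. Given the children $\Gamma$ and the configuration outside them, the fields $h-h(\partial\Gamma)$ inside are thus independent with laws $\P_\Gamma$. We repeat the construction in each child, with plus and minus exchanged, and so on.

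A white vertex $x\in D$ then has a \emph{branch} $D=D_0\supset D_1\supset\dots\supset D_T\ni x$. We call $D_j$ its $j$th \emph{generation}, and put
$$H_j=h(\partial D_j),\qquad \rho_j=\max\{s:\La_s(x)\subset D_j\},\qquad R_j=\min\{s:D_j\subset\La_s(x)\}.$$
Any event involving generation $j$ includes the condition $j\le T$. We also set
$$n(s)=\#\{j:R_j\ge s\},\qquad a(s)=\max\{j:\rho_j\ge s\}\quad(\text{for }s\le\rho_0).$$
We add the argument $x$ when several points are involved. Two facts follow from maximality.

First, $T$ is the greatest length of a decreasing sequence of domains containing $x$ with signs $-,+,-,\dots$, since the $j$th term of such a sequence lies in $D_j$.

Second, if $D\supset\Gamma\supset\Gamma'\ni x$ and $\Gamma,\Gamma'$ have opposite signs, then some generation lies between them. Indeed the last generation containing $\Gamma'$ has the sign of $\Gamma'$. Its boundary therefore avoids $\partial\Gamma$. It cannot contain $\Gamma$, because one of its children would then do so.

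\begin{lemma}[Heights are sums of signs]\label{L:signs}
There are faces $v_0,\dots,v_T$, determined by $\eta$, with $v_j$ in $D_j$ but in none of its children, such that
$$H_{j+1}-H_j=2(-1)^j\tau(v_j)\quad(j<T),\qquad h(x)-H_T=(-1)^T\tau(v_T).$$
Given $\eta$, signs attached in this way to different domains of the tree are independent.
\end{lemma}

\begin{proof}
Take $v_T=x$. For $j<T$ let $v_j$ be a face outside $D_{j+1}$ sharing an edge with it. It lies in no child of $D_j$, since children share no edge. By \eqref{level} applied in $D_j$, we have $|h(v_j)-H_j|=1$. The formulae follow because $H_j\equiv2j$ modulo $4$. Finally, a cluster of $\{e^*:e\notin\omega\}$ cannot cross an open circuit.
\end{proof}

\begin{lemma}[Few generations per scale]\label{L:count}
For each $\lambda>0$ there is $C_\lambda$ such that, for all $D\ni x$ and $s\ge1$,
$$\E_De^{\lambda n(s)}\le C_\lambda(1+\rho_0/s)^{C_\lambda}.$$
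\end{lemma}

\begin{proof}
Let $q<1/2$ be small, and let $w\in\partial D$ satisfy $|w-x|=\rho_0$. If $D_1$ exists, its boundary meets the segment $[x,w]$ and stays at distance at least $1$ from $\partial D$.

If $\rho_1>(1-q)\rho_0$, then $q\rho_0\ge1$ and $\partial D_1$ joins $\La_{q\rho_0}(w)$ to distance $\rho_0/2$ from $w$. If $\rho_0\le2qs$ and $R_1\ge s$, then $\rho_0\ge1$ and $\partial D_1$ joins $\La_{\rho_0}(x)$ to distance $s$ from $x$. By \eqref{arm}, each of these events has probability at most $Cq^\delta$.

Let $V_j=\indic{R_j\ge s}\max(1,\rho_j/(qs))^k$, which is nonincreasing in $j$. Use the second estimate when $\rho_0\le2qs$ and the first otherwise. In both cases $\E_DV_1\le(Cq^\delta+(1-q)^k)V_0$. Choose $q$ and then $k$ so that this factor is at most $e^{-2\lambda}$. The Markov property gives $\P_D(n(s)>j)\le\E_DV_j\le e^{-2\lambda j}V_0$, and the lemma follows.
\end{proof}

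\begin{lemma}[Averages are close to circuit heights]\label{L:avg}
Let $s\ge2$ and $\La_s(x)\subset D$. Let $f$ be supported in $\Z^2\cap\La_{s-1}(x)$, with $|f|\le Bs^{-2}$. Then
$$\E_D\exp\Big(\sum_uf(u)\big(h(u)-H_{a(s)}\big)\Big)\le C_B.$$
\end{lemma}

\begin{proof}
Moving the weight of each black vertex to its right neighbour changes the sum by $O(B)$. So assume that $f$ lives on the white vertices of $\La_s(x)$. Their branches agree up to generation $a(s)$.

Let $n_{yy'}$ be the number of generations $j\ge a(s)$ common to $y$ and $y'$. By Lemma \ref{L:signs}, given $\eta$ the sum is a linear combination of independent signs, with variance at most $4\sum|f(y)f(y')|n_{yy'}$. It is therefore enough to bound $\E_D\exp(2\sum|f(y)f(y')|n_{yy'})$.

Put $d=|y-y'|\vee1$ and $l_{yy'}=1+\log(2s/d)\ge1$. A common generation $j>a(s)$ has $\rho_j(y)<2s$ and $R_j(y)\ge d$. Apply Lemma \ref{L:count} from the first generation of $y$ with $\rho_j(y)<2s$. This gives $\E_De^{\lambda n_{yy'}}\le e^{C_\lambda l_{yy'}}$, and hence $\E_De^{\lambda n_{yy'}/l_{yy'}}\le e^{C_\lambda}$, for every $\lambda$. Since $\sum|f(y)f(y')|l_{yy'}\le CB^2$, Jensen's inequality with weights proportional to $|f(y)f(y')|l_{yy'}$ finishes the proof.
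\end{proof}

When $\sum f=0$ the term $H_{a(s)}$ disappears, and the bound passes to $\P$. Also $|H_{a(s)}|\le2n(s)$, so the last two lemmas give, for $s\ge8$,
\begin{equation}\label{tight}
\E_De^{\lambda|h_s(w)|}\le C_{\lambda,K}\qquad\text{if }\La_s(w)\subset D\subset\La_{Ks}(w).
\end{equation}

\section{Exponential moments}

In this section and the next, $\gamma>0$ is arbitrary and boxes are centred at a white vertex $x$. Let $\kappa=\cosh2\gamma$. By Lemma \ref{L:signs}, $\E_D(e^{\gamma H_j}\mid\eta)=\kappa^j$ for $j\le T$, and
$$Z(D):=\E_De^{\gamma h(x)}=\cosh\gamma\cdot\E_D\kappa^T .$$
Let $z(s)=z_\gamma(s)$ be the maximum of $Z(D)$ over domains with $x\in D\subset\La_{s\vee1}$. It does not depend on $x$. We shall determine its rate of growth.

\begin{prop}\label{P:exp}
For all $\eps>0$ and $1\le s\le t$,
$$c_\eps(t/s)^{\xi-\eps}\le z(t)/z(s)\le C_\eps(t/s)^{\xi+\eps}.$$
\end{prop}

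We first need two estimates which do not use (B).

\begin{lemma}[Only the inner radius matters]\label{L:harnack}
We have $z(\rho_0)\le Z(D)\le Cz(\rho_0)$. Moreover $c(t/s)^\delta\le z(t)/z(s)\le C(t/s)^C$ for $1\le s\le t$.
\end{lemma}

\begin{proof}
Let $x\in Q\subset D$. Sample $\eta$ under $\P_D$ off the interior of $Q$. By Lemma \ref{L:couple}, we can couple the rest with a sample of $\P_Q$, independent of this outer part, so that the two agree on the child of $Q$ containing $x$. With obvious notation, $T^D\ge T^Q$. Moreover $T^D\ge T^Q+2$ if the outer part has a minus domain containing a plus domain containing $Q$.

The first inequality gives $Z(D)\ge Z(Q)$, so $Z(D)\ge z(\rho_0)$. If $Q\subset\La_s$, $\La_{32s}\subset D$ and $s\ge s_0$, the second inequality and Lemma \ref{L:circ} give $Z(D)\ge(1+p^2(\kappa^2-1))Z(Q)$. Iterating proves the lower bound on $z(t)/z(s)$.

Generation $n(s)$, if it exists, lies in $\La_s$. So by Lemma \ref{L:count},
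$$Z(D)\le z(s)\,\E_D\kappa^{n(s)}\le C(1+\rho_0/s)^Cz(s).$$
This yields both upper bounds.
\end{proof}

\begin{lemma}\label{L:green}
For $s\ge1$,
\begin{equation}\label{green}
\E_D\sum_j\kappa^j\indic{R_j\ge s}\le C\Big(1+\frac{Z(D)}{z(s)}\Big).
\end{equation}
If $\La_s\subset D$, then $\E_D\kappa^{a(s)}\asymp Z(D)/z(s)$.
\end{lemma}

\begin{proof}
For $k\ge0$, consider the generations with $2^ks\le\rho_j<2^{k+1}s$, and let $i$ be the first of them. By Lemma \ref{L:count} they contribute at most $C\,\E_D(\kappa^i;i\text{ exists})$. The Markov property gives $\E_D(\kappa^iZ(D_i);i\text{ exists})\le Z(D)$, so this contribution is at most $CZ(D)/z(2^ks)$. By Lemma \ref{L:harnack} the sum over $k$ is at most $CZ(D)/z(s)$.

Now let $i$ be the first generation with $\rho_i<s$. The remaining terms again contribute at most $C\,\E_D(\kappa^i;i\text{ exists})$, and $\kappa^i\le1+\kappa\sum_j\kappa^j\indic{\rho_j\ge s}$. This proves \eqref{green}, and with it the upper bound on $\E_D\kappa^{a(s)}$. Stopping at the same $i$ gives $Z(D)\le Cz(s)\E_D\kappa^{a(s)+1}$, which is the lower bound.
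\end{proof}

\begin{proof}[Proof of Proposition \ref{P:exp}]
Let $K\ge64$, $r\ge s_0\vee8$, $R=Kr$ and $D\supset\La_R$. Put $U=H_{a(r)}-H_{a(R)}$. We claim that, uniformly in $K$,
\begin{equation}\label{U}
\E_De^{\gamma U}=\E_D\kappa^{a(r)-a(R)}\asymp z(R)/z(r).
\end{equation}
Apply Lemma \ref{L:green} from the first generation with $\rho_i<R$. The upper bound follows at once. For the lower bound it suffices that $\rho_i\ge R/64$ with probability bounded below. By Lemma \ref{L:circ}, with probability at least $p^2$ there are nested domains of opposite signs between $\La_{R/64}$ and $\La_{R/2}$. Some generation lies between them, which proves \eqref{U}.

Let $X=h_r(x)-h_R(x)$. By Lemma \ref{L:avg}, every exponential moment of $X-U$ is bounded uniformly in $r,K,D$. So for $q>1$, H\"older's inequality gives
$$c_q\big(\E_De^{\gamma X/q}\big)^q\le z(Kr)/z(r)\le C_q\big(\E_De^{q\gamma X}\big)^{1/q}.$$
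Let $D\uparrow\R^2$, and then $r\to\infty$ with $K$ fixed. By (B), $X$ converges to a centred Gaussian of variance $g\log K+O(1)$. Its exponential moments converge too, by Lemma \ref{L:avg}. Hence for large $r$,
$$c_qK^{\xi/q}\le z(Kr)/z(r)\le C_qK^{q\xi},$$
with constants independent of $K$. Take $q$ close to $1$ and then $K$ large. The ratio then lies between $K^{\xi-\eps}$ and $K^{\xi+\eps}$ for all large $r$. The proposition follows by iteration.
\end{proof}

\section{Loss of memory}

An \emph{observable of range $r\ge1$} is a real function $F$ of the heights in $\La_r$ such that $F(h+2)=e^{2\gamma}F(h)$. We measure its size by
$$\|F\|_r=\frac1{z(r)}\sup_{D\supset\La_r}\E_D\big(|F|;a(r)=0\big),$$
and only consider observables for which this is finite. Lemma \ref{L:harnack} gives $\|e^{\gamma h(x)}\|_r\le C$ for every $r$. Lemma \ref{L:avg} gives $\|e^{\gamma h_r(x)}\|_r\le C/z(r)$. The next result takes the place of the Cameron--Martin formula.

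\begin{prop}\label{P:mem}
There is a function $\psi$, depending only on $\cc$ and $\gamma$ and tending to $0$ at infinity, with the following property. For each observable $F$ of range $r$ there is a number $\ell(F)$ such that
$$|\E_DF-\ell(F)Z(D)|\le\psi(M)\|F\|_rZ(D)\qquad\text{whenever }M\ge1,\ D\supset\La_{Mr}.$$
\end{prop}

\begin{lemma}[Circuits persist under the bias]\label{L:persist}
Let $r\le s\le t$ and $D\supset\La_t$. Then $\E_D|F|\le C\|F\|_rZ(D)$, and
$$\E_D\big(|F|;\text{ at most one generation lies between $\La_s$ and $\La_t$}\big)\le C(s/t)^\delta\|F\|_rZ(D).$$
\end{lemma}

\begin{proof}
Assume $\|F\|_r=1$. Decomposing according to the value of $a(r)$ and using \eqref{green},
$$\E_D|F|=\E_D\sum_j\kappa^j\indic{\rho_j\ge r}\E_{D_j}\big(|F|;a(r)=0\big)\le CZ(D).$$
Applying this bound in $D_1$ when $r\le\rho_1<s$, we get $\E_{D'}(|F|;a(s)=0)\le Cz(s)$ for every $D'\supset\La_s$.

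On the event in the statement, $a(s)\le n(t)$. The event $\{j\le n(t)\}$ means that $j=0$ or $R_{j-1}\ge t$. So decomposing according to $a(s)$ bounds the expectation by
$$Cz(s)\Big(1+\kappa\,\E_D\sum_j\kappa^j\indic{R_j\ge t}\Big)\le C\frac{z(s)}{z(t)}Z(D).$$
Lemma \ref{L:harnack} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:mem}]
Assume $\|F\|_r=1$, and put $u(D)=\E_DF/Z(D)$, so that $|u|\le C$. Let $\mathrm{osc}(s)$ be the oscillation of $u$ over all domains containing $\La_s$. It suffices to show that $\mathrm{osc}(Mr)\to0$ as $M\to\infty$, uniformly in $r$ and $F$.

Let $\Gamma_t$ be the largest plus domain in $\La_t$ containing $x$. For $D\supset\La_t$ define
$$\pi_D^t(\Gamma)=\frac{\E_D(e^{\gamma h(x)};\Gamma_t=\Gamma)}{Z(D)}=\E_D\big(e^{\gamma h(\partial\Gamma)};\Gamma_t=\Gamma\big)\frac{Z(\Gamma)}{Z(D)}.$$
One of any two consecutive generations is a plus domain. So for $t\ge Mr$, the Markov property and Lemma \ref{L:persist} give
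\begin{equation}\label{mean}
u(D)=\sum_{\Gamma\supset\La_{t/M}}\pi_D^t(\Gamma)u(\Gamma)+O(M^{-\delta}),\qquad
\sum_{\Gamma\supset\La_{t/M}}\pi^t_D(\Gamma)=1-O(M^{-\delta}).
\end{equation}

We show that the measures $\pi^t_D$ have a common part. Take $M\ge4(s_0\vee1)$. By the second estimate in \eqref{mean}, there is a constant $M_0$ such that, for all $D\supset\La_{M_0t}$, the measure $\pi_D^{M_0t}$ gives mass at least $1/2$ to domains $D'$ with $\La_{4t}\subset D'\subset\La_{M_0t}$.

Take such a $D'$, and let $\Gamma\supset\La_{t/4}$. Given $\eta$, the mean of $e^{\gamma h(\partial\Gamma)}$ is at least $1$ by symmetry. Also $Z(\Gamma)\ge cZ(D')$ by Lemma \ref{L:harnack}. With $\varpi$ from Lemma \ref{L:circ}(ii) at scale $t$, we obtain
$$\pi^t_{D'}(\Gamma)\ge c\,\P_{D'}(\Gamma_t=\Gamma)\ge c\sum_Q\varpi(Q)\P_Q(\Gamma_t=\Gamma).$$
By Lemma \ref{L:circ}(i), the sum of the right side over $\Gamma\supset\La_{t/4}$ is at least $cp^2$. The Markov property gives $\pi_D^t\ge\sum_{D'}\pi_D^{M_0t}(D')\pi_{D'}^t$. Thus all the measures $\pi_D^t$ with $D\supset\La_{M_0t}$ dominate a single measure on domains containing $\La_{t/4}$. Its mass is at least a constant $c_0>0$, independent of $M$ and $t$.

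Subtracting \eqref{mean} for two domains cancels this common part, and so
$$\mathrm{osc}(M_0t)\le(1-c_0)\,\mathrm{osc}(t/M)+CM^{-\delta}.$$
Therefore $\mathrm{osc}((M_0M)^kr)\le C(1-c_0)^k+CM^{-\delta}$, which is small for large $M$ and $k$.
\end{proof}

The functional $\ell(F)=\lim_{D\uparrow\R^2}\E_DF/Z(D)$ is linear. We apply it to two observables, and define
\begin{equation}\label{m}
F_x=\tfrac12\big(e^{\gamma h(x)}+e^{\gamma h(x+(1,0))}\big),\qquad F_x^r=e^{\gamma h_r(x)},\qquad m(r)=\frac{\ell(F_x)}{\ell(F_x^r)}.
\end{equation}
Since $F_x\asymp e^{\gamma h(x)}$, we have $\ell(F_x)\asymp1$. Given $\eta$, the variable $h_r(x)-H_{a(r)}$ is centred and independent of $H_{a(r)}$. Hence $\E_DF_x^r\ge\E_D\kappa^{a(r)}\ge cZ(D)/z(r)$, and Lemma \ref{L:persist} gives the matching upper bound. So $m(r)$ is well defined and does not depend on $x$, and
\begin{equation}\label{mz}
m(r)\asymp z(r),\qquad \|F_x\|_r+\|m(r)F^r_x\|_r\le C,\qquad \ell\big(F_x-m(r)F^r_x\big)=0 .
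\end{equation}

\section{Uniform integrability}

From here on $0<\gamma<2/\sqrt g$, that is, $\xi<2$. Sums over $x$ and $y$ run over white vertices. We now carry out the truncation of \cite{B} on the tree.

\begin{prop}\label{P:UI}
The variables $L^{-2}z(L)^{-1}\sum_{x\in D}e^{\gamma h(x)}$ under $\P_D$, for all $L$ and all domains $D$ of diameter at most $L$, are uniformly integrable.
\end{prop}

Since $\gamma\cdot g\gamma-\xi=\xi<2$, we can fix $\alpha>g\gamma$ and $\beta$ with $\gamma\alpha-\xi<\beta<2$. Proposition \ref{P:exp} then gives
\begin{equation}\label{beta}
(L/d)^{\gamma\alpha}z(d)\le C(L/d)^\beta z(L),\qquad1\le d\le L.
\end{equation}
Say that generation $j$ of $x$ is \emph{$(A,L)$-good} if
$$H_j\le A+\alpha\log(L/R_j).$$
Let $G_{A,L}(x)$ be the event that all generations of $x$ are $(A,L)$-good.

\begin{lemma}[Bad points carry little mass]\label{L:bad}
There is $\lambda>0$ such that, whenever $x\in D\subset\La_L(x)$,
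$$\E_D\big(e^{\gamma h(x)};G_{A,L}(x)^c\big)\le Ce^{-\lambda A}z(L).$$
\end{lemma}

\begin{proof}
As $\xi'(\gamma)=g\gamma<\alpha$, we can choose $\lambda>0$ with $\xi(\gamma+\lambda)-\xi(\gamma)<\lambda\alpha$. By a union bound and the Markov property, the expectation is at most
$$e^{-\lambda A}\,\E_D\sum_je^{(\gamma+\lambda)H_j}(R_j/L)^{\lambda\alpha}Z(D_j).$$
Group the terms according to $R_j\in[s,2s)$, where $s\le L$ is a power of $2$. In such a group $Z(D_j)\le Cz(s)$. By \eqref{green} at the parameter $\gamma+\lambda$, the group contributes at most
$$Ce^{-\lambda A}(s/L)^{\lambda\alpha}z_\gamma(s)\frac{z_{\gamma+\lambda}(L)}{z_{\gamma+\lambda}(s)}\le Ce^{-\lambda A}(s/L)^\delta z_\gamma(L).$$
The last step uses Proposition \ref{P:exp} at both parameters. Now sum over $s$.
\end{proof}

\begin{lemma}[Two good points]\label{L:two}
Let $x,y\in D\subset\La_L(x)$ and $d=|x-y|\vee1$. Let $G$ be the event that the last generation of $x$ which contains $y$ is $(A,L)$-good. Then
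$$\E_D\big(e^{\gamma h(x)+\gamma h(y)};G\big)\le Ce^{\gamma A}(L/d)^\beta z(L)^2 .$$
\end{lemma}

\begin{proof}
Let $j$ be that generation. Since $R_j\ge d$, on $G$ we have $e^{\gamma H_j}\le e^{\gamma A}(L/d)^{\gamma\alpha}$. If $y$ lies in no child of $D_j$, then $h(y)\le H_j+1$. Otherwise its child does not contain $x$, so $\rho_{j+1}(y)\le d$. Condition on the configuration off the interior of this child. This determines $h(x)$ and $G$, and by Lemma \ref{L:harnack} the conditional mean of $e^{\gamma h(y)}$ is at most $Ce^{\gamma H_j}z(d)$.

The expectation is therefore at most $Ce^{\gamma A}(L/d)^{\gamma\alpha}z(d)\,\E_De^{\gamma h(x)}$. We conclude by \eqref{beta}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:UI}]
Split the sum according to $G_{A,L}(x)$. The bad part has mean at most $Ce^{-\lambda A}$. Because $\beta<2$, the good part has second moment at most $Ce^{\gamma A}$.
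\end{proof}

Suppose that $\La_{2n}(w)\subset D\subset\La_{8n}(w)$. Then $\E_De^{\gamma h(x)}\ge z(n)$ for $x\in\La_n(w)$, so uniform integrability gives, for large $n$,
\begin{equation}\label{nontriv}
\P_D\Big(\sum_{x\in\La_n(w)}e^{\gamma h(x)}\ge c\,n^2z(n)\Big)\ge c .
\end{equation}

\section{Convergence}

The main step is to replace the exponential of the height by the exponential of its local average.

\begin{prop}\label{P:coarse}
For each $\eps>0$ there is $M_1$ with the following property. Let $r\ge8$, and let $S$ be a set of white vertices such that $\La_{M_1r}(x)\subset D\subset\La_L(x)$ for all $x\in S$. Then for any numbers $|f_x|\le1$,
$$\E_D\Big|\sum_{x\in S}f_x\big(F_x-m(r)F_x^r\big)\Big|\le\eps L^2z(L).$$
\end{prop}

\begin{proof}
We shall choose $A$, then $M$, then $M_1\ge M^2$. Note that $\#S\le CL^2$. Put $t=M^2r$, and let $J=J(x)$ be the first generation contained in $\La_t(x)$. Let $\mathcal F_x$ record the branch of $x$ and its heights up to generation $J$. Define
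\begin{align*}
E_x&=\{J\text{ exists},\ D_J\supset\La_{Mr}(x),\ \text{all generations $j\le J$ are $(A,L)$-good}\},\\
E'_x&=\{H_j-H_J\le A'+\alpha\log(t/R_j)\text{ for all }j\ge J\}.
\end{align*}
When $J$ exists, write $W_x=\E_D(e^{\gamma h(x)}\mid\mathcal F_x)=e^{\gamma H_J}Z(D_J)$. On $E_x$ we have $z(t)\le CM^CZ(D_J)$. So by Lemma \ref{L:bad} applied in $D_J$, we can fix $A'=A'(M)$ such that
\begin{equation}\label{inner}
\E_D\big(F_x\mathbf 1_{(E'_x)^c}\mid\mathcal F_x\big)\le W_x/M\qquad\text{on }E_x.
\end{equation}
The truncated variables are $U_x=F_x\mathbf 1_{E_x\cap E'_x}$ and $V_x=m(r)F_x^r\mathbf 1_{E_x}$.

\emph{Cost of the truncation.} By Lemma \ref{L:persist} and \eqref{mz}, the event that no generation lies between $\La_{Mr}(x)$ and $\La_t(x)$ contributes at most $CM^{-\delta}z(L)$ to the mean of $F_x+m(r)F_x^r$. Outside this event, the conditional mean given $\mathcal F_x$ is at most $CW_x$. So by Lemma \ref{L:bad}, the event that some generation $j\le J$ is bad contributes at most a further $Ce^{-\lambda A}z(L)$. Together with \eqref{inner}, this gives
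\begin{equation}\label{L1}
\E_D|F_x-U_x|+\E_D|m(r)F_x^r-V_x|\le C\big(M^{-\delta}+e^{-\lambda A}\big)z(L).
\end{equation}
It remains to bound the second moment of $\sum f_x(U_x-V_x)$.

\emph{Distant pairs.} By Proposition \ref{P:mem} in $D_J$, together with \eqref{mz} and \eqref{inner},
$$\big|\E_D(U_x-V_x\mid\mathcal F_x)\big|\le\psi_1(M)W_x\mathbf 1_{E_x},\qquad\psi_1(M)=C\psi(M)+1/M.$$
Suppose $|x-y|>2t$. Then $D_{J(x)}(x)$ and $D_{J(y)}(y)$ are disjoint. Given $\mathcal F_x$ and $\mathcal F_y$, the configurations inside them are independent. Also the last common generation precedes $J(x)$, so it is good on $E_x$. Lemma \ref{L:two} gives
\begin{align*}
\big|\E_D(U_x-V_x)(U_y-V_y)\big|&\le\psi_1(M)^2\,\E_D\big(e^{\gamma h(x)+\gamma h(y)};E_x\cap E_y\big)\\
&\le C\psi_1(M)^2e^{\gamma A}(L/|x-y|)^\beta z(L)^2 .
\end{align*}
These pairs contribute at most $C\psi_1(M)^2e^{\gamma A}L^4z(L)^2$.

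\emph{Close pairs.} Partition the plane into squares of side $t$. By Cauchy--Schwarz,
$$\sum_{|x-y|\le2t}(U_x+V_x)(U_y+V_y)\le C\sum_{|x-y|\le t}U_xU_y+Ct^2\sum_xV_x^2 .$$
On $E_x\cap E'_x$ we have $R_J\ge t/M$, so all generations of $x$ are $(A+A'+\alpha\log M,L)$-good. By Lemma \ref{L:two}, the first sum has mean at most $C_{A,M}(r/L)^{2-\beta}L^4z(L)^2$. For the second, \eqref{tight} in $D_J$ and the bound on $H_J$ give
$$\E_D(V_x^2\mid\mathcal F_x)\le C_Mz(r)^2e^{2\gamma H_J}\mathbf 1_{E_x}\le C_{A,M}(L/r)^{\gamma\alpha}z(r)W_x\mathbf 1_{E_x}.$$
So $\E_DV_x^2\le C_{A,M}(L/r)^\beta z(L)^2$ by \eqref{beta}, and the second term obeys the same bound as the first.

Since $L\ge M_1r$, the expectation in the proposition, divided by $L^2z(L)$, is at most
$$Ce^{-\lambda A}+CM^{-\delta}+C\psi_1(M)e^{\gamma A/2}+C_{A,M}M_1^{-(2-\beta)/2}.$$
Choosing $A$, $M$ and $M_1$ in this order makes it less than $\eps$.
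\end{proof}

\begin{proof}[Proof of Theorem \ref{T:conv}]
Let $f$ be continuous and supported in $\La_b$. Put
$$I_{N,\eps}(f)=\frac{2\eps^\xi}{N^2}\sum_xf(x/N)e^{\gamma(h_{\eps N}(x)-h_N(0))},\qquad k_{N,\eps}=\frac{m(\eps N)}{\eps^\xi m(N)}.$$
In this proof a \emph{double limit} means $N\to\infty$ followed by $\eps\to0$.

For fixed $\eps$, the process $y\mapsto h_{\eps N}(Ny)-h_N(0)$ converges to $\Phi_\eps$ in finite-dimensional distributions, by (B). Its derivatives in $y$ are sums of the kind in Lemma \ref{L:avg} with total weight zero, so all their moments are bounded. The convergence thus holds in law for the locally uniform topology. Hence $I_{N,\eps}(f)$ converges in law to $\eps^\xi\int fe^{\gamma\Phi_\eps}$, jointly with the field and for finitely many $\eps$ and $f$. As $\eps\to0$, this integral converges in probability to $\mu(f)$.

Next we show that $\mu_N(f)$ is tight, and that in the double limit
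\begin{equation}\label{approx}
\mu_N(f)-k_{N,\eps}I_{N,\eps}(f)\to0\quad\text{in $\P$-probability}.
\end{equation}
These variables depend on finitely many gradients, so it suffices to prove bounds under $\P_D$ which are uniform in $D\supset\La_{KN}$. By \eqref{arm}, with probability at least $1-C_bK^{-\delta}$ there is a plus domain between $\La_{(b+2)N}$ and $\La_{KN}$. Condition on the largest one, $\Gamma$. Then we may work under $\P_\Gamma$, with $K$ fixed.

There $h_N(0)$ is tight by \eqref{tight}. The sum of $e^{\gamma h(u)}$ over $\La_{(b+1)N}$ has mean at most $C_KN^2m(N)$. So $\mu_N(f)$ is tight, and by continuity of $f$ we may replace $\sum_uf(u/N)e^{\gamma h(u)}$ by $2\sum_xf(x/N)F_x$. Proposition \ref{P:coarse}, with $r=\eps N$ and $L=2KN$, now gives \eqref{approx} under $\P_\Gamma$, uniformly in $\Gamma$. Letting $K\to\infty$ proves both claims.

It remains to show that $k_{N,\eps}\to1$ as $N\to\infty$. Take $f\ge0$ with $f\ge1$ on $\La_1$. Conditioning on the largest plus domain between $\La_{2N}$ and $\La_{8N}$, and using \eqref{nontriv} and \eqref{tight}, we get $\P(\mu_N(f)\ge c)\ge c$. On the other hand, $\mu_N(f)$ is tight, and $\mu(f)$ is finite and not almost surely zero. So \eqref{approx} forces $k_{N,\eps}$ to stay bounded away from $0$ and $\infty$ in the double limit.

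Fix $\lambda>0$ and apply \eqref{approx} at $\eps$ and at $\lambda\eps$. Since $I_{N,\eps}(f)-I_{N,\lambda\eps}(f)\to0$ in probability, it follows that in the double limit
$$\frac{k_{N,\lambda\eps}}{k_{N,\eps}}=\frac{m(\lambda\eps N)}{\lambda^\xi m(\eps N)}\to1 .$$
The upper and lower limits of this ratio as $N\to\infty$ through the reals do not depend on $\eps$. Hence $m(\lambda N)/m(N)\to\lambda^\xi$, and in particular $k_{N,\eps}\to1$.

Now \eqref{approx} shows that $\mu_N(f)\to\mu(f)$ in law, jointly with the field and for any finite family of test functions. This is the stated convergence.
\end{proof}

\section{Thick points and the maximum}

\begin{proof}[Proof of Theorem \ref{T:max}]
For the upper bounds, take any $b>0$ and use Proposition \ref{P:exp} with the parameter $b/g$, which need not be subcritical. Since neighbouring heights differ by one,
$$\E_D\#\{u:h(u)\ge b\log N\}\le C_KN^{2-b^2/g}z_{b/g}(2KN)=N^{2-b^2/(2g)+o(1)}.$$
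Markov's inequality gives both upper bounds.

For the lower bounds, let $b<2\sqrt g$, let $\eps>0$ be small, and define $\gamma<2/\sqrt g$ by $g\gamma=b+2\eps$. Consider first a domain with $\La_{2n}(w)\subset\Gamma\subset\La_{8n}(w)$. For small $\lambda>0$, Proposition \ref{P:exp} gives
\begin{align*}
\E_\Gamma\big(e^{\gamma h(x)};|h(x)-g\gamma\log n|>\eps\log n\big)&\le\sum_\pm n^{\mp\lambda g\gamma-\lambda\eps}z_{\gamma\pm\lambda}(16n)\\
&=n^{\xi-\lambda\eps+g\lambda^2/2+o(1)}=o(z(n)).
\end{align*}
So \eqref{nontriv} remains true, with a smaller constant, when the sum is restricted to points with $|h(x)-g\gamma\log n|\le\eps\log n$. Each remaining term is at most $n^{2\xi+\gamma\eps}$. Therefore, with $\P_\Gamma$-probability at least some $c_1>0$,
\begin{equation}\label{many}
\#\{x\in\Gamma:h(x)\ge(b+\eps)\log n\}\ge n^{2-\xi-\gamma\eps-o(1)}.
\end{equation}

Fix an integer $k$, put $n=N/(20k)$, and place $k$ boxes $\La_{8n}(w_i)$ in $\La_N$ at mutual distance at least $n$. Let $\Gamma_i$ be the largest plus domain between $\La_{2n}(w_i)$ and $\La_{8n}(w_i)$. By Lemma \ref{L:circ}, each exists with probability at least $p$ given $\eta$ in the other boxes. Given those which exist, the fields $h-h(\partial\Gamma_i)$ inside them are independent with laws $\P_{\Gamma_i}$. So with probability at least $1-(1-pc_1)^k$, one of these fields satisfies \eqref{many}.

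By \eqref{tight}, both $h_n(w_i)$ and $h_n(w_i)-h(\partial\Gamma_i)$ are tight as $N\to\infty$. Hence so is $h(\partial\Gamma_i)$. With probability tending to one, the points counted in \eqref{many} therefore have height at least $b\log N$.

Letting $k\to\infty$ and then $\eps\to0$ proves the lower bound on the number of thick points. In particular such points exist for every $b<2\sqrt g$, which gives the lower bound on the maximum.
\end{proof}

\end{document}
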